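\documentclass{amsart}
\usepackage{amssymb}

\title[A noncommutative Weyl--von Neumann theorem]{A noncommutative
Weyl--von Neumann theorem: the case of a $\sigma$-finite von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{InnerTh}{Theorem}
\newenvironment{Th}[1]
{\renewcommand\theInnerTh{#1}\InnerTh}
{\endInnerTh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
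\newcommand{\UU}{\mathcal{U}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\Lat}{\mathbf{Lat}}
\newcommand{\Alg}{\mathcal{A}lg}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\begin{document}

\begin{abstract}
By Voiculescu's Weyl--von Neumann theorem, two representations of a separable
C*-algebra on a separable Hilbert space are approximately unitarily equivalent
in norm as soon as they are so in the weak operator topology. We prove that
this remains true when $\bb(\hh)$ is replaced by any $\sigma$-finite von
Neumann algebra. No nuclearity or K-theoretic hypothesis is needed. As
consequences, rank classifies the representations of a separable nuclear
C*-algebra in any von Neumann algebra with separable predual, and McDuff
factors are separably $\Z$-stable and have a norm dense set of reducible
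operators. We also show that property $\Gamma$ does not imply this density.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a separable unital C*-algebra. By a \emph{representation} of $\A$
in a von Neumann algebra $\M$ we mean a unital *-homomorphism $\A \to \M$.
When $\M = \bb(\hh)$, with $\hh$ separable, representations are classified up
to approximate unitary equivalence by the noncommutative Weyl--von Neumann
theorem of D. Voiculescu. With the additions of W. Arveson and D. Hadwin, it
reads as follows:

\begin{Th}{A}
(\cite{Voiculescu}, \cite{Arveson}, \cite{Hadwin})
For representations $\phi, \psi$ of $\A$ in $\bb(\hh)$, the following are
equivalent:
\begin{enumerate}
\item Each of $\phi$, $\psi$ is a pointwise weak limit of unitary conjugates
of the other.
\item There are unitaries $u_n$ such that, for all $a \in \A$, the operators
$u_n \phi(a) u_n^* - \psi(a)$ are compact and tend to $0$ in norm.
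\item $\phi(a)$ and $\psi(a)$ have the same rank, for all $a \in \A$.
\end{enumerate}
\label{Th:A}
\end{Th}

From his theorem Voiculescu deduced the relative bicommutant theorem for the
Calkin algebra, and the norm density of the reducible operators, which was
the eighth problem of Halmos \cite{Halmos}. T. Giordano and P. W. Ng
\cite{GiordanoNg} took the same route to the bicommutant theorem for simple
coronas of stable algebras, using the absorption theorem of Elliott and
Kucerovsky \cite{EK}.

Does Theorem \ref{Th:A} hold in other von Neumann algebras? H. Ding and
Hadwin \cite{DingHadwin} studied this question, reading rank as the
Murray--von Neumann class of the range projection, and proved the rank
criterion for approximately homogeneous $\A$. A. Ciuperca, Giordano, Ng and
Z. Niu \cite{CGNN} characterized nuclearity and injectivity by uniqueness
theorems in the weak* topology. Absorption theorems in norm are known for
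nuclear maps into properly infinite algebras; see \cite{CGNN}, \cite{LSS} and
\cite{HMS}. A finite algebra leaves no room for absorption. For II$_1$
factors, S. Hua and S. White \cite{HuaWhite} recently showed that the trace
determines a faithful nuclear representation in norm, provided that $\A$ is
exact and satisfies the universal coefficient theorem (UCT).

Our main result is that the passage from the weak topology to the norm
requires none of these hypotheses:

\begin{Th}{B}
Let $\A$ be a separable unital C*-algebra, $\M$ a $\sigma$-finite von Neumann
algebra, and $\J$ a weak* dense, norm-closed ideal of $\M$. Let $\phi, \psi$
be representations of $\A$ in $\M$, each of which is a pointwise weak* limit
of unitary conjugates of the other.

Then there is a norm continuous path of unitaries $(U_t)_{t \geq 1}$ in $\M$
such that, for all $a \in \A$, the elements $U_t \phi(a) U_t^* - \psi(a)$ lie
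in $\J$ and tend to $0$ in norm.
\label{Th:B}
\end{Th}

In particular, in a II$_1$ factor, approximate unitary equivalence in the trace
norm $\| \cdot \|_2$ and in the operator norm are the same relation.

The rank criterion does need some amenability. The automorphism of
$L(\mathbb{F}_2)$ which exchanges the two generators preserves rank, but it is
not approximately inner. It is enough to assume amenability on one side:

\begin{Th}{C}
Let $\A$ be a separable unital C*-algebra and $\M$ a von Neumann algebra with
separable predual. Suppose that $\A$ is nuclear or that $\M$ is injective.

Then two representations of $\A$ in $\M$ are approximately unitarily
equivalent in norm if and only if they have the same rank.
\label{Th:C}
\end{Th}

We then turn to Halmos's problem. An element of a factor is \emph{reducible}
if it commutes with a projection of that factor other than $0$ and $1$. For
factors with separable predual, the reducible elements are norm dense in the
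properly infinite case \cite{HMS}, and nowhere dense in a II$_1$ factor
without property $\Gamma$ \cite{ShenShi}. To our knowledge, parts (1) and (2)
below are new even for the hyperfinite II$_1$ factor $\R$.

\begin{Th}{D}
Among II$_1$ factors with separable predual:
\begin{enumerate}
\item the McDuff factors are exactly those which are separably $\Z$-stable as
C*-algebras;
\item the reducible elements of a McDuff factor are norm dense;
\item there is a factor with property $\Gamma$ whose reducible elements are not
norm dense.
\end{enumerate}
\label{Th:D}
\end{Th}

The paper is organized as follows. Section 2 contains the definitions and
three preliminary lemmas.

Theorem \ref{Th:B} is proved in Section 3 (as Theorem \ref{thm:main}). The key
step is Proposition \ref{prop:key}: a unitary which almost commutes with a
representation \emph{at one vector} almost agrees, at that vector, with a
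unitary which almost commutes with the representation \emph{in norm}. We use
this to correct a sequence of weak intertwiners until it converges strongly,
at a summable cost in norm. The back-and-forth scheme is modelled on the
homogeneity theorems of Powers \cite{Powers}, Kishimoto--Ozawa--Sakai
\cite{KOS} and Futamura--Kataoka--Kishimoto \cite{FKK}.

In Section 4 we prove Theorem \ref{Th:C} (as Theorem \ref{thm:rank}). In
Section 5 we prove Theorem \ref{Th:D}, together with an analogue for McDuff
factors of the reflexivity theorem of \cite{Voiculescu} and \cite{GiordanoNg}.

\section{Preliminaries in the theory of approximate equivalence}

Throughout, $\A$ is a separable unital C*-algebra, and ideals are two-sided
and norm-closed. If a von Neumann algebra acts on $\hh$, we also let it act
diagonally on $\hh^n$. We refer to \cite{Takesaki} for comparison of
projections and direct integrals, and to \cite{BrownOzawa} for nuclearity and
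injectivity.

\begin{df}
Let $\phi, \psi$ be representations of $\A$ in a von Neumann algebra $\M$, and
let $\J$ be an ideal of $\M$.
\begin{enumerate}
\item We write $\phi \prec \psi$ if there is a net of unitaries
$u_\lambda \in \M$ with $u_\lambda^* \psi(a) u_\lambda \to \phi(a)$ weak*, for
all $a \in \A$.
\item $\phi$ and $\psi$ are \emph{approximately unitarily equivalent} if there
are unitaries $u_n \in \M$ with $\| u_n \phi(a) u_n^* - \psi(a) \| \to 0$, for
all $a \in \A$.
\item $\phi$ and $\psi$ are \emph{asymptotically unitarily equivalent modulo
$\J$} if there is a norm continuous path of unitaries $(U_t)_{t \geq 1}$ in
$\M$ such that, for all $a \in \A$, $U_t \phi(a) U_t^* - \psi(a)$ lies in $\J$
for every $t$ and tends to $0$ in norm.
\end{enumerate}
\end{df}

The first two lemmas are routine.

\begin{lem}
Let $w$ be a partial isometry in a von Neumann algebra
$\PP \subseteq \bb(\hh)$, and let $\eta \in \hh$ and $\epsilon > 0$.

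Then there is a unitary $u \in \PP$ with $\| (u w^* w - w) \eta \| < \epsilon$.
\label{lem:extend}
\end{lem}

\begin{proof}
Put $p = w^*w$. Cutting by a central projection, we may assume that $p$ is
finite or properly infinite. Equivalent finite projections have equivalent
complements, so in the first case $w = up$ for a unitary $u$.

In the second case, write $p = \sum_{j \geq 1} p_j$ with $p_j \sim p$, and take
$q = p_1 + \dots + p_m$ with $\| (p-q) \eta \| < \epsilon/2$. As
$p - q \sim p$, we have $1 - q \sim 1$. In the same way $1 - wqw^* \sim 1$.
Hence $wq = uq$ for a unitary $u$, and $(up - w)\eta = (u - w)(p - q)\eta$ has
norm less than $\epsilon$.
\end{proof}

\begin{lem}
For representations $\phi, \psi$ of $\A$ in $\M \subseteq \bb(\hh)$, the
following are equivalent:
\begin{enumerate}
\item $\phi \prec \psi$.
\item There is a net of contractions $s_\lambda \in \M$ with
$s_\lambda^* \psi(a) s_\lambda \to \phi(a)$ weak*, for all $a \in \A$.
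\item For all $n \geq 1$, $\zeta \in \hh^n$, $\delta > 0$ and finite
$G \subseteq \A$, there is a unitary $u \in \M$ with
$\| (u \phi(a) - \psi(a) u) \zeta \| < \delta$ for all $a \in G$.
\end{enumerate}
\label{lem:weak}
\end{lem}

\begin{proof}
It is clear that (3) implies (1) and that (1) implies (2). Assume (2). Then
$s_\lambda^* s_\lambda \to 1$ weak*, and
$\| (s_\lambda \phi(a) - \psi(a) s_\lambda) \zeta \|^2$ equals
$$\langle s_\lambda^* s_\lambda \phi(a) \zeta, \phi(a) \zeta \rangle
- 2 \operatorname{Re} \langle s_\lambda^* \psi(a) s_\lambda \zeta,
\phi(a) \zeta \rangle
+ \langle s_\lambda^* \psi(a^*a) s_\lambda \zeta, \zeta \rangle,$$
which tends to $0$. Let $s_\lambda = w_\lambda |s_\lambda|$ be the polar
decomposition. Since
$s_\lambda^* s_\lambda \leq |s_\lambda| \leq w_\lambda^* w_\lambda \leq 1$,
both $|s_\lambda|$ and $w_\lambda^* w_\lambda$ tend strongly to $1$. So, for
large $\lambda$, Lemma \ref{lem:extend} provides a unitary which is as close to
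$s_\lambda$ as we wish on the direct sum of the vectors $\zeta$ and
$\phi(a)\zeta$, $a \in G$. This gives (3).
\end{proof}

If $\M$ has a faithful normal tracial state, it follows that $\phi \prec \psi$
exactly when there are unitaries with
$\| u_n \phi(a) u_n^* - \psi(a) \|_2 \to 0$ for all $a$. In this case $\prec$
is symmetric.

The next lemma is the convexity argument behind quasicentral approximate units
\cite{Arveson}. It was used for relative commutants in biduals by Farah
\cite{Farah}; compare also the lifting of tracial central sequences in
\cite{KR}.

\begin{lem}
Let $\B$ be an ideal of a C*-algebra $\D$, and let $\rho : \D \to \bb(\hh)$ be
a *-homomorphism which is nondegenerate on $\B$. Let $F \subseteq \D$ be
finite, and let $k \in \rho(\D)''$ be self-adjoint and commute with $\rho(F)$.

Then there is a bounded net of self-adjoint elements $h_\lambda \in \B$ such
that $\rho(h_\lambda) \to k$ strongly and $\| [h_\lambda, d] \| \to 0$ for all
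$d \in F$.
\label{lem:lift}
\end{lem}

\begin{proof}
There is a central projection $c \in \D^{**}$ such that the normal extension of
$\rho$ vanishes on $(1-c)\D^{**}$ and maps $c \D^{**}$ isomorphically onto
$\rho(\D)''$. By nondegeneracy, $c \D^{**} \subseteq \B^{**}$. The element
$\tilde{k} \in c \D^{**}$ corresponding to $k$ commutes with $F$.

Given $\zeta \in \hh^n$ and $\epsilon > 0$, consider the convex set
$$C = \{ h \in \B : h = h^*, \ \| h \| \leq \| k \|, \
\| (\rho(h) - k) \zeta \| < \epsilon \}.$$
By Kaplansky's density theorem, $\tilde{k}$ is in the $\sigma$-strong closure
of $C$. Hence $0$ is in the weak closure of the convex subset
$\{ ([h,d])_{d \in F} : h \in C \}$ of $\D^F$. By the Hahn--Banach theorem, it
is in the norm closure.
\end{proof}

\section{Generalization of Voiculescu's Weyl--von Neumann theorem}

We begin with the proposition on which Theorem \ref{thm:main} rests. Note that
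$G$ and $\delta$ depend neither on the representation nor on the vector.

\begin{prop}
Let $F \subseteq \A$ be finite and let $\epsilon, r > 0$. Then there are a
finite set $G \subseteq \A$ and $\delta > 0$ with the following property.

Let $\psi$ be a representation of $\A$ in a von Neumann algebra
$\M \subseteq \bb(\hh)$, and let $\J$ be a weak* dense ideal of $\M$. Suppose
that a unitary $z \in \M$ and a vector $\eta \in \hh$, with
$\| \eta \| \leq r$, satisfy
$$\| [z, \psi(a)] \eta \| < \delta \quad (a \in G).$$
Then there is a self-adjoint $h \in \J$ such that
$$\| e^{ih} \eta - z \eta \| < \epsilon \quad \text{and} \quad
\| [h, \psi(a)] \| < \epsilon \quad (a \in F).$$
\label{prop:key}
\end{prop}

\begin{proof}
Suppose not. Let $G_1 \subseteq G_2 \subseteq \cdots$ be finite sets with dense
union in $\A$, and let $\M_n \subseteq \bb(\hh_n)$, $\J_n$, $\psi_n$, $z_n$,
$\eta_n$ be a counterexample for $G = G_n$ and $\delta = 1/n$.

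Let $\hh$ be the ultraproduct of the Hilbert spaces $\hh_n$ along a free
ultrafilter, and let $\rho$ be the natural action of $\D = \prod_n \M_n$ on
$\hh$. An approximate unit of $\J_n$ converges strongly to $1$, so $\rho$ is
nondegenerate on the ideal $\B = \prod_n \J_n$. Put
$$\N = \rho(\D)'', \quad \Psi(a) = \rho((\psi_n(a))_n), \quad
z = \rho((z_n)_n), \quad \eta = (\eta_n)_n \in \hh.$$
Then $z \Psi(a) \eta = \Psi(a) z \eta$ for every $a \in \A$.

Let $p$ be the projection onto the closed span of $\N' \Psi(\A) \eta$. This
space contains $\eta$ and is invariant under $\N'$ and $\Psi(\A)$. Thus
$p \eta = \eta$, and $p$ belongs to the von Neumann algebra
$\PP = \Psi(\A)' \cap \N$. For $y \in \N'$ and $a, b \in \A$,
$$z \Psi(a) \, y \Psi(b) \eta = y \Psi(ab) z \eta
= \Psi(a) z \, y \Psi(b) \eta.$$
Therefore $z \Psi(a) p = \Psi(a) z p$, and $zp$ is a partial isometry in $\PP$
with initial projection $p$. By Lemma \ref{lem:extend}, there is a unitary
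$v \in \PP$ with $\| v \eta - z \eta \| < \epsilon$. As $\PP$ is a von Neumann
algebra, $v = e^{ik}$ for a self-adjoint $k \in \PP$.

The map $x \mapsto e^{ix}$ is strongly continuous on bounded sets of
self-adjoint operators. So Lemma \ref{lem:lift} gives a self-adjoint
$h = (h_n)_n \in \B$ with
$$\| \rho(e^{ih}) \eta - z \eta \| < \epsilon \quad \text{and} \quad
\sup_n \| [h_n, \psi_n(a)] \| < \epsilon \quad (a \in F).$$
Then $\| e^{ih_n} \eta_n - z_n \eta_n \| < \epsilon$ for some $n$, which is a
contradiction.
\end{proof}

\begin{thm}
Let $\phi, \psi$ be representations of $\A$ in a $\sigma$-finite von Neumann
algebra $\M$, and let $\J$ be a weak* dense ideal of $\M$.

Then the following are equivalent:
\begin{enumerate}
\item $\phi \prec \psi$ and $\psi \prec \phi$.
\item $\phi$ and $\psi$ are approximately unitarily equivalent.
\item $\phi$ and $\psi$ are asymptotically unitarily equivalent modulo $\J$.
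\end{enumerate}
\label{thm:main}
\end{thm}

By adjoining a unit, the same holds for nonunital algebras and maps. The
hypothesis of $\sigma$-finiteness cannot be dropped, because condition (1)
does not distinguish between different infinite ranks on a nonseparable
Hilbert space.

Since $\prec$ is symmetric in a II$_1$ factor, we obtain at once:

\begin{cor}
Let $\M$ be a II$_1$ factor.
\begin{enumerate}
\item The unitary orbit of an element of $\M$ has the same closure for
$\| \cdot \|$ and for $\| \cdot \|_2$.
\item If an automorphism of $\M$ is a pointwise $\| \cdot \|_2$-limit of inner
automorphisms, then it is the pointwise norm limit of a net of inner
automorphisms. This applies to every automorphism of $\R$.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the implication from (1) to (3) needs proof. As $\M$ is $\sigma$-finite,
we may assume that it acts on a Hilbert space $\hh$ with a separating unit
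vector $\xi$.

Let $F_1 \subseteq F_2 \subseteq \cdots$ be finite subsets of the unit ball of
$\A$ whose union is dense in it. Let $G_k$ and $\delta_k$ be given by
Proposition \ref{prop:key} for $F = F_k$, $\epsilon = 2^{-k}$ and
$r = \sqrt{k}$. We may assume that $F_k \subseteq G_k \subseteq G_{k+1}$ and
$\delta_{k+1} \leq \delta_k \leq 2^{-k}$.

We construct unitary conjugates $\phi_k$ of $\phi$ and $\psi_k$ of $\psi$,
unitaries $u_k \in \M$, and $k$-tuples of unit vectors $x^k, y^k \in \hh^k$,
such that
\begin{equation}
y^k = u_k x^k \quad \text{and} \quad
\| (u_k \phi_k(a) - \psi_k(a) u_k) x^k \| < \delta_k / 2 \quad (a \in G_k).
\label{eq:ind}
\end{equation}
This condition is unchanged when $(\phi_k, \psi_k, u_k, x^k, y^k)$ is replaced
by $(\psi_k, \phi_k, u_k^*, y^k, x^k)$. To start, take $\phi_1 = \phi$,
$\psi_1 = \psi$ and $x^1 = \xi$, and get $u_1$ from Lemma \ref{lem:weak}.

Suppose that stage $k$ is complete and that $k$ is even. Put
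$x^{k+1} = (x^k, \xi)$. Since $\phi_k \prec \psi_k$, there is a unitary
$w \in \M$ with
\begin{equation}
\| (w \phi_k(a) - \psi_k(a) w) x^{k+1} \| < \delta_{k+1}/2
\quad (a \in G_{k+1}).
\label{eq:w}
\end{equation}
Let $z = u_k w^*$ and $\eta = w x^k \in \hh^k$. For $a \in G_k$, the vector
$$[z, \psi_k(a)] \eta = z (\psi_k(a) w - w \phi_k(a)) x^k
+ (u_k \phi_k(a) - \psi_k(a) u_k) x^k$$
has norm less than $\delta_k$. By Proposition \ref{prop:key}, there is a
self-adjoint $h_k \in \J$ with
\begin{equation}
\| e^{ih_k} w x^k - y^k \| < 2^{-k} \quad \text{and} \quad
\| [h_k, \psi_k(a)] \| < 2^{-k} \quad (a \in F_k).
\label{eq:h}
\end{equation}
Set
$$\phi_{k+1} = \phi_k, \quad \psi_{k+1} = \Ad(e^{ih_k}) \circ \psi_k, \quad
u_{k+1} = e^{ih_k} w, \quad y^{k+1} = u_{k+1} x^{k+1}.$$
Then (\ref{eq:w}) is exactly (\ref{eq:ind}) at stage $k+1$.

If $k$ is odd, we use $\psi_k \prec \phi_k$ and perform the same step on
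$(\psi_k, \phi_k, u_k^*, y^k, x^k)$. In that case $y^{k+1} = (y^k, \xi)$,
$\psi_{k+1} = \psi_k$ and $\phi_{k+1} = \Ad(e^{ih_k}) \circ \phi_k$, where
$\| [h_k, \phi_k(a)] \| < 2^{-k}$ for $a \in F_k$.

Let us show that $(u_k)$ converges. By (\ref{eq:h}), step $k$ moves each
existing entry of the two tuples by at most $2^{-k}$. So, for $k \geq j$,
\begin{equation}
\| x^k_j - x^j_j \| \leq 2^{1-j} \quad \text{and} \quad
\| y^k_j - y^j_j \| \leq 2^{1-j}.
\label{eq:move}
\end{equation}
For odd $j$ we have $x^j_j = \xi$, whence
$\| u_k \xi - y^j_j \| \leq 2^{2-j}$ for all $k \geq j$. For even $j$ we have
$y^j_j = \xi$, whence $\| u_k^* \xi - x^j_j \| \leq 2^{2-j}$ for all
$k \geq j$. Thus $(u_k \xi)$ and $(u_k^* \xi)$ are Cauchy sequences. As
$\M' \xi$ is dense in $\hh$, both $(u_k)$ and $(u_k^*)$ converge strongly, and
the limit $u$ of $(u_k)$ is a unitary of $\M$.

Next, define norm continuous paths of unitaries $V_t, W_t \in 1 + \J$ by
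$V_1 = W_1 = 1$ and, for $t \in [k, k+1]$,
$$(V_t, W_t) =
\begin{cases}
(e^{i(t-k)h_k} V_k, \ W_k) & \text{if $k$ is odd,} \\
(V_k, \ e^{i(t-k)h_k} W_k) & \text{if $k$ is even.}
\end{cases}$$
Then $\phi_k = \Ad(V_k) \circ \phi$ and $\psi_k = \Ad(W_k) \circ \psi$. For
$t \in [k, k+1]$ and $a \in F_k$,
$$\| V_t \phi(a) V_t^* - \phi_k(a) \| \leq 2^{-k} \quad \text{and} \quad
\| W_t \psi(a) W_t^* - \psi_k(a) \| \leq 2^{-k}.$$
Hence $\Ad(V_t) \circ \phi$ and $\Ad(W_t) \circ \psi$ converge pointwise in
norm to representations $\phi_\infty$ and $\psi_\infty$, which agree modulo
$\J$ with $\phi$ and $\psi$ respectively.

For odd $j \leq k$ and $a \in F_k$, (\ref{eq:ind}) and (\ref{eq:move}) give
$$\| (u_k \phi_k(a) - \psi_k(a) u_k) \xi \| \leq 2^{-k} + 2^{2-j}.$$
Letting $k \to \infty$ and then $j \to \infty$, we get
$(u \phi_\infty(a) - \psi_\infty(a) u) \xi = 0$ for $a \in \bigcup_k F_k$, and
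so for all $a \in \A$. Since $\xi$ is separating,
$\psi_\infty = \Ad(u) \circ \phi_\infty$.

Finally, put $U_t = W_t^* u V_t$. Then
$$W_t (U_t \phi(a) U_t^* - \psi(a)) W_t^*
= u (V_t \phi(a) V_t^* - \phi_\infty(a)) u^*
+ (\psi_\infty(a) - W_t \psi(a) W_t^*).$$
Both terms on the right lie in $\J$ and tend to $0$ in norm.
\end{proof}

For properly infinite algebras, the theorem contains an absorption criterion
in which nuclearity plays no role. If $S, T \in \M$ are isometries with
$SS^* + TT^* = 1$, write
$\phi \oplus \psi = S \phi(\cdot) S^* + T \psi(\cdot) T^*$.

\begin{cor}
In Theorem \ref{thm:main}, let $\M$ be properly infinite. Suppose that there
are isometries $v_n \in \M$ such that $v_n^* \to 0$ strongly and
$v_n^* \phi(a) v_n \to \psi(a)$ weak*, for all $a \in \A$.

Then $\phi$ and $\phi \oplus \psi$ are asymptotically unitarily equivalent
modulo $\J$.
\end{cor}

\begin{proof}
We have $S^* (\phi \oplus \psi)(a) S = \phi(a)$. In the other direction, the
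contractions $s_n = (1 - v_n v_n^*) S^* + v_n T^*$ satisfy
$s_n^* \phi(a) s_n \to (\phi \oplus \psi)(a)$ weak*. Apply Lemma
\ref{lem:weak} and Theorem \ref{thm:main}.
\end{proof}

\section{The rank problem of Ding and Hadwin}

Write $\supp(x)$ for the support projection of a positive element $x$. Two
representations $\phi, \psi$ of $\A$ in $\M$ \emph{have the same rank} if
$\supp \phi(a) \sim \supp \psi(a)$ in $\M$, for every $a \in \A_+$.

By Theorem \ref{thm:main}, the rank problem is a question about the weak*
topology. The weak* statement that we need, Proposition \ref{prop:factor}, is
close to the results of \cite{CGNN}; we give a full proof. We first record two
standard facts.

\begin{lem}
Let $\M$ be a von Neumann algebra.
\begin{enumerate}
\item If $x, y \in \M_+$, $\| x - y \| \leq t$ and $r \geq 0$, then
$\supp (x - r - t)_+ \precsim \supp (y - r)_+$.
\item If a sequence of projections $p_n$ increases to $p$, and
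$p_n \precsim q$ for all $n$, then $p \precsim q$.
\end{enumerate}
\label{lem:rank}
\end{lem}

\begin{proof}
In (1), the projections $\supp (x - r - t)_+$ and $1 - \supp (y - r)_+$ have
infimum zero. In (2), we may assume that $q$ is finite or properly infinite.
We move $p_1, p_2 - p_1, \dots$ successively onto orthogonal subprojections of
$q$. This is possible by cancellation of finite projections in the first case,
and because $q$ is a sum of infinitely many copies of itself in the second.
\end{proof}

We will also use the following theorem of Kirchberg (\cite{KP}, Proposition
1.7). If $\D$ is a unital simple purely infinite C*-algebra and
$\gamma : \D \to \D$ is a nuclear unital completely positive (u.c.p.) map, then
$\gamma$ is a pointwise norm limit of maps $d \mapsto s^* d s$, with $s$ an
isometry of $\D$.

\begin{prop}
Let $\phi, \psi$ be representations of $\A$ in a $\sigma$-finite factor $\M$,
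with the same rank. Suppose that $\A$ is nuclear or that $\M$ is injective.

Then $\phi \prec \psi$.
\label{prop:factor}
\end{prop}

\begin{proof}
Let $\K$ be the ideal of $\M$ generated by the finite projections. Thus
$\K = \M$ if $\M$ is finite, and $\K = 0$ if $\M$ is of type III. A positive
element $x$ lies in $\K$ exactly when $\supp (x - t)_+$ is finite for all
$t > 0$. So $\phi^{-1}(\K) = \psi^{-1}(\K)$; call this ideal $\I$. Extend
$\phi$ and $\psi$ normally to $\A^{**}$, and let $e$ be the unit of
$\PP = \phi(\I^{**})$. It commutes with $\phi(\A)$.

\emph{Step 1. The map $e\phi(\cdot)$ is a pointwise weak* limit of maps
$w^* \psi(\cdot) w$, where $w \in \M$ is a partial isometry and $w^* w$ is a
finite subprojection of $e$.}

We may assume that $e \neq 0$. Then $\M$ has a faithful normal semifinite
trace $\Tr$. The formula $\Tr(x) = \int_0^\infty \Tr(\supp (x - t)_+) \, dt$
shows that $\Tr \circ \phi = \Tr \circ \psi$ on $\A_+$.

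By functional calculus of a strictly positive element, $\I$ has an increasing
commutative approximate unit $(b_n)$ such that $r_n = \supp \phi(b_n)$ is
finite. The normal positive functionals $x \mapsto \Tr \phi(b_n x b_n)$ and
$x \mapsto \Tr \psi(b_n x b_n)$ agree on $\I$, hence on $\I^{**}$. For positive
$x \in \I^{**}$, the numbers
$\Tr \phi(b_n x b_n) = \Tr \phi(x^{1/2} b_n^2 x^{1/2})$ increase to
$\Tr \phi(x)$, and likewise for $\psi$. So $\Tr \phi(x) = \Tr \psi(x)$. It
follows that $\theta(\phi(x)) = \psi(x)$, for $x \in \I^{**}$, defines a trace
preserving *-homomorphism $\theta : \PP \to \M$.

Fix $r = r_n$. The finite algebra $r \PP r$ is injective. If $\A$ is nuclear,
this is because $\I^{**}$ is injective; if $\M$ is injective, it is because
$r \PP r$ is the range of a conditional expectation on $r \M r$. Let
$F \subseteq \A$ be finite and $\epsilon > 0$. By Connes' theorem
\cite{Connes}, there are a finite dimensional unital *-subalgebra
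$\E \subseteq r \PP r$ and elements $y_a \in \E$ with
$\| r \phi(a) r - y_a \|_2 < \epsilon$ for $a \in F$. As $\M$ is a factor and
$\theta$ preserves the trace, there is $w \in \M$ with $w^* w = r$ and
$w y w^* = \theta(y)$ for all $y \in \E$. Then
$w^* \psi(a) w = w^* \theta(r \phi(a) r) w$, and so
$$\| w^* \psi(a) w - r \phi(a) r \|_2 < 2 \epsilon \quad (a \in F).$$
On bounded sets, $\| \cdot \|_2$-convergence implies weak* convergence. Since
$r_n$ increases to $e$, Step 1 follows.

If $\M$ is finite, then $e = 1$ and we are done by Lemma \ref{lem:weak}.
Assume from now on that $\M$ is infinite. Let $\Sigma$ be the pointwise weak*
closure of the set of maps $s^* \psi(\cdot) s$, with $s \in \M$ a contraction.

\emph{Step 2. Let $w$ be as in Step 1, and let $\alpha : \A/\I \to M_n$ and
$\beta : M_n \to \M$ be u.c.p. maps. Then $\Sigma$ contains the map}
\begin{equation}
a \mapsto w^* \psi(a) w + (1 - e) \beta(\alpha(a + \I)) (1 - e).
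\label{eq:map}
\end{equation}

Let $\pi : \M \to \M/\K$ be the quotient map. All infinite projections of $\M$
are equivalent to $1$, so $\M/\K$ is simple and purely infinite. As
$\pi \circ \psi$ has kernel $\I$, Arveson's extension theorem gives a u.c.p.
map $\tilde{\alpha} : \M/\K \to M_n$ with
$\tilde{\alpha}(\pi(\psi(a))) = \alpha(a + \I)$. Choose isometries
$t_j \in \M$ with $\sum_{j \geq 1} t_j t_j^* = 1$, and put
$\beta_\infty(y) = \sum_j t_j \beta(y) t_j^*$.

Let $F \subseteq \A$ be finite and $\epsilon > 0$. Apply Kirchberg's theorem to
$\pi \circ \beta_\infty \circ \tilde{\alpha}$, and lift the resulting isometry
to a contraction $S \in \M$. As $ww^* \in \K$, we may replace $S$ by
$(1 - ww^*)S$, so that $w^* S = 0$. There are then $k_a \in \K$ with
$$\| S^* \psi(a) S - \beta_\infty(\alpha(a + \I)) - k_a \| < \epsilon
\quad (a \in F).$$
Put $s_j = w + S t_j (1 - e)$. This is a contraction, since
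$s_j^* s_j \leq w^* w + 1 - e$.

As $t_j^* \to 0$ strongly, the two cross terms of $s_j^* \psi(a) s_j$ tend to
$0$ weak*. Moreover, $t_j^* k t_j \to 0$ weak* for every $k \in \K$. Indeed,
it is enough to check this for a nonzero finite projection $k$, and then
$\sum_j \Tr(t_j^* k t_j) = \Tr(k) < \infty$. Finally,
$t_j^* \beta_\infty(\cdot) t_j = \beta$. So every pointwise weak* cluster point
of the maps $s_j^* \psi(\cdot) s_j$ is within $\epsilon$ of (\ref{eq:map}) on
$F$. This proves Step 2.

Now choose a state $\omega$ of $\A/\I$. Either $\A/\I$ is nuclear or $\M$ is
semidiscrete. In both cases, the u.c.p. map
$a + \I \mapsto (1 - e) \phi(a) + \omega(a + \I) e$ is a pointwise weak* limit
of maps $\beta \circ \alpha$ as in Step 2. By the two steps,
$\phi = e \phi(\cdot) + (1 - e) \phi(\cdot)$ belongs to $\Sigma$, and Lemma
\ref{lem:weak} gives $\phi \prec \psi$.
\end{proof}

\begin{thm}
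Let $\M$ be a von Neumann algebra with separable predual, and let $\J$ be a
weak* dense ideal of $\M$. Suppose that $\A$ is nuclear or that $\M$ is
injective.

Then, for representations $\phi, \psi$ of $\A$ in $\M$, the conditions of
Theorem \ref{thm:main} hold if and only if $\phi$ and $\psi$ have the same
rank.
\label{thm:rank}
\end{thm}

In a finite factor, equal traces give equal ranks, and the proof of
Proposition \ref{prop:factor} uses only the injectivity of $\phi(\A)''$. With
Theorem \ref{thm:main}, this removes the UCT from the theorem of Hua and White
quoted in the introduction:

\begin{cor}
Let $\phi, \psi$ be representations of $\A$ in a II$_1$ factor $(\M, \tau)$,
with $\phi(\A)''$ injective.

Then $\phi$ and $\psi$ are approximately unitarily equivalent if and only if
$\tau \circ \phi = \tau \circ \psi$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
By Lemma \ref{lem:rank}, approximately unitarily equivalent representations
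have the same rank.

Conversely, suppose that $\phi$ and $\psi$ have the same rank. Let $\M$ act on
a separable Hilbert space $\hh$. Decompose it as a direct integral of factors
$\M_x \subseteq \bb(\hh_x)$ over a standard probability space, and let
$\phi_x, \psi_x$ be the components of $\phi, \psi$. If $\M$ is injective, then
so is almost every $\M_x$ (\cite{Connes}).

Fix a countable dense subset $C$ of $\A_+$. For almost every $x$, we have
$\supp (\phi_x(b) - t)_+ \sim \supp (\psi_x(b) - t)_+$ for all $b \in C$ and
all rational $t > 0$. For such $x$ and $t$, and $a \in \A_+$, choose $b \in C$
with $\| a - b \| \leq t$. By Lemma \ref{lem:rank}(1),
$$\supp (\phi_x(a) - 2t)_+ \precsim \supp (\phi_x(b) - t)_+
\sim \supp (\psi_x(b) - t)_+ \precsim \supp \psi_x(a).$$
By Lemma \ref{lem:rank}(2) and symmetry, $\phi_x$ and $\psi_x$ have the same
rank. So $\phi_x \prec \psi_x$ almost everywhere, by Proposition
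\ref{prop:factor}.

Let $\zeta = (\zeta_x)_x \in \hh^n$, let $G \subseteq \A$ be finite, and let
$\delta > 0$. Consider the pairs $(x, u)$, with $u$ a unitary of $\M_x$, such
that
$$\| (u \phi_x(a) - \psi_x(a) u) \zeta_x \| < \delta \quad (a \in G).$$
After a null set is discarded, they form a Borel set with nonempty fibres. By
von Neumann's selection theorem, this set has a measurable section, which is a
unitary of $\M$ as in Lemma \ref{lem:weak}(3). Hence $\phi \prec \psi$, and by
symmetry $\psi \prec \phi$.
\end{proof}

\section{Halmos's question}

Recall that a II$_1$ factor $\M$ with separable predual is \emph{McDuff} if
$\M \cong \M \vt \R$. By \cite{McDuff}, this holds as soon as $\M$ has two
bounded central sequences whose commutators do not tend to $0$ in
$\| \cdot \|_2$. Let $\Z$ be the Jiang--Su algebra and $\Q$ the universal UHF
algebra. For $\E = \Z$ or $\Q$, a unital C*-algebra is \emph{separably
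$\E$-stable} if each of its separable subsets lies in a separable unital
sub-C*-algebra $\D$ with $\D \cong \D \otimes \E$.

\begin{thm}
Let $\M$ be a II$_1$ factor with separable predual.

Then the following are equivalent:
\begin{enumerate}
\item $\M$ is McDuff.
\item For every finite $F \subseteq \M$ and $\epsilon > 0$, there is a unital
embedding $\iota : \R \to \M$ with $\| [\iota(y), x] \| \leq \epsilon \| y \|$
for all $x \in F$ and $y \in \R$.
\item $\M$ is separably $\Q$-stable.
\item $\M$ is separably $\Z$-stable.
\end{enumerate}
\label{thm:McDuff}
\end{thm}

\begin{proof}
Assume (1), and write $\M = \N \vt \R$. An isomorphism
$\theta_0 : \R \to \R \vt \R$ agrees with $y \mapsto y \otimes 1$, up to
unitary conjugacy, on each unital matrix subalgebra. Hence
$x \mapsto x \otimes 1$ is a pointwise $\| \cdot \|_2$-limit of unitary
conjugates of the isomorphism
$\theta = \mathrm{id}_{\N} \otimes \theta_0 : \M \to \M \vt \R$. By Theorem
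\ref{thm:main}, applied to $C^*(F, 1)$, there is a unitary $u$ with
$\| u \theta(x) u^* - x \otimes 1 \| \leq \epsilon/2$ for $x \in F$. Then
$\iota(y) = \theta^{-1}(u^* (1 \otimes y) u)$ satisfies (2).

Assume (2). Starting from a given separable set, construct separable unital
sub-C*-algebras $\D_1 \subseteq \D_2 \subseteq \cdots$ of $\M$ such that there
is a sequence of unital embeddings $\Q \to \D_{n+1}$ commuting asymptotically,
in norm, with $\D_n$. Then $\D = \overline{\bigcup_n \D_n}$ admits an
asymptotically central sequence of unital embeddings of $\Q$. So
$\D \cong \D \otimes \Q$ by \cite{TomsWinter}, Theorem 2.2, and (3) holds.

As $\Q \cong \Q \otimes \Z$, (3) implies (4).

Assume (4), and take $\D \cong \D \otimes \Z$ separable, unital and weak* dense
in $\M$. There is an asymptotically central sequence of unital embeddings
$\iota_n : \Z \to \D$. Choose $x, y \in \Z$ with $[x, y] \neq 0$. Then
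$(\iota_n(x))$ and $(\iota_n(y))$ are central sequences of $\M$. As $\Z$ is
simple with a unique trace, $\| [\iota_n(x), \iota_n(y)] \|_2$ is a nonzero
constant. This gives (1).
\end{proof}

Let $\M_{\UU}$ be the norm ultrapower of $\M$ along a free ultrafilter on
$\mathbb{N}$. For $\A \subseteq \M_{\UU}$, we use the notation of
\cite{Voiculescu} and \cite{GiordanoNg}: $\Lat(\A)$ is the set of projections
$e \in \M_{\UU}$ with $(1 - e) \A e = 0$, and $\Alg(\Lat(\A))$ is the set of
$x \in \M_{\UU}$ with $(1 - e) x e = 0$ for all $e \in \Lat(\A)$.

\begin{cor}
Let $\M$ be a McDuff II$_1$ factor with separable predual.

Then the reducible elements are norm dense in $\M$. Moreover,
$\A = \Alg(\Lat(\A))$ in $\M_{\UU}$, for every separable unital sub-C*-algebra
$\A$ of $\M$.
\label{cor:Halmos}
\end{cor}

\begin{proof}
Given $x \in \M$, Theorem \ref{thm:McDuff}(2) gives a projection $p$ of trace
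$1/2$ with $\| [p, x] \| \leq \epsilon$. The reducible element
$pxp + (1-p)x(1-p)$ is within $\epsilon$ of $x$.

By the same theorem, $\A' \cap \M_{\UU}$ contains a unital copy of $M_2$, so it
has the form $M_2(\E)$ with $\E$ unital. Such an algebra is generated by
projections, namely by those of $M_2$ together with the projections
$\frac{1}{2} \left( \begin{smallmatrix} 1 & v \\ v^* & 1 \end{smallmatrix}
\right)$, for $v \in \E$ unitary. Since $\Lat(\A)$ is the set of projections of
$\A' \cap \M_{\UU}$, we conclude that $\Alg(\Lat(\A))$ is the relative
bicommutant of $\A$. By Farah's theorem \cite{Farah}, a separable unital
sub-C*-algebra of an ultrapower of a simple unital C*-algebra is its own
relative bicommutant.
\end{proof}

Property $\Gamma$ provides projections which are almost central in
$\| \cdot \|_2$. The next example shows that it need not provide any which are
almost central in norm.

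\begin{prop}
There is a II$_1$ factor with separable predual and property $\Gamma$ whose
reducible elements are not norm dense.
\label{prop:Gamma}
\end{prop}

\begin{proof}
Let $\mathbb{F}_3 = \langle a, b, c \rangle$ act on the circle $\mathbb{T}$,
with $a$ and $b$ acting trivially and $c$ by an irrational rotation. Let
$\N = L^\infty(\mathbb{T}) \rtimes \mathbb{F}_3$, with canonical unitaries
$u_g$, trace $\tau$, and expectation $E$ onto $L^\infty(\mathbb{T})$.

The nonamenable group $\langle a, b \rangle$ acts on
$\mathbb{F}_3 \setminus \{ 1 \}$ by conjugation, with cyclic stabilizers. So
there is $\kappa > 0$ such that
$\| \zeta \|^2 \leq \kappa \sum_{s = a, b} \| s \zeta - \zeta \|^2$ for all
$\zeta \in \ell^2(\mathbb{F}_3 \setminus \{ 1 \})$. Applying this at almost
every point of $\mathbb{T}$ to the Fourier coefficients of $y \in \N$, we get
\begin{equation}
E(yy^*) - |E(y)|^2 \leq \kappa \sum_{s = a, b} E(d_s d_s^*),
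\quad \text{where } d_s = u_s y u_s^* - y.
\label{eq:gap}
\end{equation}
Thus the centre of $\N$ lies in $L^\infty(\mathbb{T})$, and $\N$ is a factor by
ergodicity. It has property $\Gamma$, because a suitable sequence of nontrivial
characters of $\mathbb{T}$ is asymptotically invariant under the rotation.

Choose $0 < \delta < 1/2$ with $2 \kappa \delta^2 < 3/16$. We claim that a
projection $p \in \N$ with $\| [p, u_s] \| \leq \delta$ for $s = a, b, c$ is
$0$ or $1$. Put $f = E(p)$. By (\ref{eq:gap}) with $y = p$, we have
$f - f^2 < 3/16$, so $f$ takes no value in $[1/4, 3/4]$. Since
$\| u_c f u_c^* - f \| \leq \delta$, the set $\{ f > 1/2 \}$ is invariant under
the rotation. Replacing $p$ by $1 - p$ if necessary, we may therefore assume
that $f < 1/4$ almost everywhere. Now $d_s$ is a difference of two projections
with equal traces, so $\tau(d_s^2) = 2 \tau(p d_s^2 p) \leq 2 \delta^2 \tau(p)$.
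Integrating (\ref{eq:gap}) gives
$$\tfrac{3}{4} \tau(p) \leq \tau(f - f^2) \leq 4 \kappa \delta^2 \tau(p)
\leq \tfrac{3}{8} \tau(p).$$
Hence $p = 0$, and the claim is proved.

The factor $M_4(\N)$ also has property $\Gamma$. Consider its element
$$x = \begin{pmatrix} 1&0&0&0 \\ 0&2&0&0 \\ 0&0&3&0 \\ 0&0&0&4 \end{pmatrix}
+ i \begin{pmatrix} 0&1&1&1 \\ 1&0&u_a&u_b \\ 1&u_a^*&0&u_c \\
1&u_b^*&u_c^*&0 \end{pmatrix}.$$
The C*-algebra generated by $x$ contains $M_4 \otimes 1$ and the unitaries
$1 \otimes u_s$, for $s = a, b, c$. If $x$ were a norm limit of reducible
elements, there would be projections $p_n \neq 0, 1$ commuting asymptotically,
in norm, with this algebra. Then $\| p_n - 1 \otimes q_n \| \to 0$ for some
projections $q_n \in \N$, and $\| [q_n, u_s] \| \to 0$. By the claim, $q_n$ is
$0$ or $1$ for large $n$. So is $p_n$, which is a contradiction.
\end{proof}

This completes the proof of Theorem \ref{Th:D}. We do not know whether the
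reducible elements can be norm dense in a II$_1$ factor with separable predual
which is not McDuff.

We end with a remark on the last step of Corollary \ref{cor:Halmos}. Farah
asked whether the ultrapower in his theorem can be replaced by the bidual: is
$(\A' \cap \D^{**})' \cap \D = \A$ for each unital sub-C*-algebra $\A$ of a
separable unital simple purely infinite $\D$? (See \cite{Farah}, Question 5.2,
and the end of \cite{GiordanoNg}.) The answer is negative. Let $X$ be the
Cantor minimal system obtained from an irrational rotation by doubling the
points of one orbit, and put
$$\A = (C(\mathbb{T}) \rtimes \mathbb{Z}) \otimes \mathcal{O}_2 \ \subsetneq \
\D = (C(X) \rtimes \mathbb{Z}) \otimes \mathcal{O}_2.$$
The two copies of the doubled orbit and the complement of their union are
invariant Borel sets, and $X \to \mathbb{T}$ is injective on each of them.
Their characteristic functions are therefore central projections of $\D^{**}$
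which, together with $\A$, generate $\D^{**}$. So $\A' \cap \D^{**}$ is the
centre of $\D^{**}$, and $(\A' \cap \D^{**})' \cap \D = \D$.

\end{document}
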